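\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The stochastic heat flow as a 3d black noise]{The critical 2d stochastic heat flow is a three-dimensional black noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
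\maketitle

\begin{abstract}
We prove that the critical two-dimensional stochastic heat flow is a black noise over space-time $\R^3$, as conjectured by Ganguly, Ginsburg and Himwich. We also compute the spectral measure of its linear observables. As a result, the flow can be recovered from its behavior off a closed set if and only if that set is polar for an explicit L\'evy process. The main tool is the associativity of the flow.
\end{abstract}

\section{Introduction}

We consider the small $\eps$ limit of the It\^o equation
\begin{align}\label{eq:SHE}
\begin{cases}
\partial_tZ^\eps_{s,t}(x,y)=\frac12\Delta_yZ^\eps_{s,t}(x,y)+\sqrt{\beta_\eps}\,\xi_\eps(t,y)Z^\eps_{s,t}(x,y),\quad t>s,\ y\in\R^2,\\
Z^\eps_{s,s}(x,\cdot)=\delta_x.
\end{cases}
\end{align}
Here $\xi_\eps$ is a space-time white noise $\xi$ convolved in space with $\eps^{-2}\chi(\cdot/\eps)$, where $\chi$ is a smooth, even, compactly supported probability density. The coupling lies in the critical window $\beta_\eps=2\pi/|\log\eps|+\kappa/|\log\eps|^2$. The measures $Z^\eps_{s,t}(x,y)\,\d x\,\d y$ converge in law to a process $Z=\{Z_{s,t}\}_{s\le t}$ of random measures on $\R^2\times\R^2$, the \emph{critical stochastic heat flow}. Caravenna, Sun and Zygouras \cite{CSZ23} constructed $Z$ from directed polymers, and the convergence of \eqref{eq:SHE} is due to Tsai \cite{Tsa24}. The law of $Z$ depends on one parameter $\theta\in\R$, determined by $\kappa$ and $\chi$, which is arbitrary and fixed below.

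We realize $Z$ on its canonical space, where the space-time translations $\{T_w\}_{w\in\R^3}$ preserve the measure. Let $\F$ be the $\sigma$-field generated by $Z$, and let $\F_{s,t}$ be generated by the $Z_{a,b}$ with $s\le a\le b\le t$. All $\sigma$-fields are completed.

Gu and Tsai \cite{GT25} proved that $Z^\eps$ becomes independent of $\xi$ as $\eps\to0$. Thus there is no driving noise that tells us where in space-time the randomness of $Z$ is located. Whether it can be located at all is expressed by the following notion, due to Tsirelson \cite{Tsi04}; see also \cite{EF16}. A \emph{box} is a product of open intervals, possibly unbounded. A \emph{noise over $\R^n$} consists of a measure-preserving action $\{T_w\}_{w\in\R^n}$ on a probability space and $\sigma$-fields $\F(D)$, indexed by boxes, with these properties:
\begin{itemize}
\item $\F(\R^n)$ is the whole $\sigma$-field, and $T_w$ carries $\F(D)$ to $\F(D+w)$;
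\item if a hyperplane cuts $D$ into boxes $D_1,D_2$, then $\F(D_1)$ and $\F(D_2)$ are independent and together generate $\F(D)$.
\end{itemize}
A nontrivial noise is \emph{black} if $X=0$ is the only $X\in L^2$ such that, for all such cuts,
\begin{align}\label{eq:linear}
\E[X\mid\F(D)]=\E[X\mid\F(D_1)]+\E[X\mid\F(D_2)].
\end{align}

Black noises over $\R$ were first built by Tsirelson and Vershik \cite{TV98}. Over $\R^2$, the examples are critical percolation (Schramm and Smirnov \cite{SS11}), the Brownian web (Ellis and Feldheim \cite{EF16}), and the directed landscape (Ganguly, Ginsburg and Himwich \cite{GGH26}, following the result in the time direction of Himwich and Parekh \cite{HP24}). We know of no earlier example over $\R^n$ with $n\ge3$.

For the stochastic heat flow, the main theorem of \cite{GT25} says that $\{\F_{s,t}\}$ is a black noise over $\R$. Ganguly, Ginsburg and Himwich \cite{GGH26} conjecture that $Z$ is a black noise over $\R^3$. In support of this they estimate the effect of resampling a plane of disorder in the lattice polymer. One still has to define local $\sigma$-fields in the limit, prove that they are independent, and show that no information is stored on the boundaries between regions.

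Our first result proves the conjecture, and it allows very rough boundaries. We write $\Lambda^\delta$ for the closed $\delta$-neighborhood of $\Lambda$ and $|\Lambda|$ for its Lebesgue measure.

\begin{theorem}\label{th:noise}
There exist $\sigma$-fields $\F(D)\subset\F$, indexed by the open sets $D\subset\R^3$ and increasing in $D$, for which the following assertions hold.
\begin{enumerate}
\item $\F(\R^3)=\F$, $\F((s,t)\times\R^2)=\F_{s,t}$, and $T_w$ carries $\F(D)$ to $\F(D+w)$.
\item If $D\cap D'=\emptyset$, then $\F(D)$ and $\F(D')$ are independent and generate $\F(D\cup D')$.
\item $\F(D\setminus\Lambda)=\F(D)$ for every open $D$ and every closed $\Lambda$ such that
\begin{align}\label{eq:thin}
\liminf_{\delta\to0}\,|\Lambda^\delta\cap O|\log(1/\delta)=0\quad\text{for every ball $O$}.
\end{align}
\end{enumerate}
In particular, the critical stochastic heat flow is a black noise over $\R^3$.
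\end{theorem}

Condition \eqref{eq:thin} holds for planes, and for every closed set that locally has upper Minkowski dimension less than $3$. In Section \ref{sec:rough} we show that the power of the logarithm cannot be lowered.

Theorem \ref{th:noise}(3) comes from an exact formula. Let $p_t(x)=(2\pi t)^{-1}\e^{-|x|^2/(2t)}$. Let $S$ be the gamma subordinator, so that $S_u$ has density $t^{u-1}\e^{-t}/\Gamma(u)$. Put $Y_u=B(S_u/2)$, where $B$ is an independent planar Brownian motion. Then $L=(S,Y)$ is a L\'evy process in $\R^3$. Let $R_u$ be the closure of $\{L_v:0\le v\le u\}$. We call a closed set $\Lambda$ \emph{polar} if $\P\{(w+R_u)\cap\Lambda\ne\emptyset\}=0$ for every $u$ and almost every $w\in\R^3$.

Given $s<t$ and nonnegative $\varphi,\psi\in C_c(\R^2)$, set $X=Z_{s,t}(\varphi\otimes\psi)$. Define a measure $\mu$ on the compact subsets $R$ of $\R^3$ by
\begin{align}\label{eq:mu}
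\mu(\mathcal A)&=(\E X)^2\one_{\mathcal A}(\emptyset)+4\pi\int_s^t\d a\int_{\R^2}\d z\,(p_{a-s}\varphi)(z)^2\int_0^\infty\d u\,\e^{\theta u}\\
&\qquad\times\E\Big[\e^{S_u}\one_{\{a+S_u<t\}}(p_{t-a-S_u}\psi)(z+Y_u)^2\,\one_{\mathcal A}\big((a,z)+R_u\big)\Big].\nonumber
\end{align}

\begin{theorem}\label{th:spectral}
\begin{enumerate}
\item For every open set $D\subset\R^3$,
\begin{align}\label{eq:spectral}
\big\|\E[X\mid\F(D)]\big\|_2^2=\mu\{R\subset D\}.
\end{align}
\item A closed set $\Lambda$ satisfies $\F(\R^3\setminus\Lambda)=\F$ if and only if it is polar. In that case $\F(D\setminus\Lambda)=\F(D)$ for every open $D$.
\end{enumerate}
\end{theorem}

In the language of \cite{Tsi04}, $\mu$ is the spectral measure of $X$. Part (2) determines all the domains along which the flow factorizes: $\F(D)$ and $\F(\R^3\setminus\overline D)$ generate $\F$ exactly when $\partial D$ is polar.

Both theorems rest on associativity. Following Esary et al.\ \cite{EPW67}, a family of random variables is \emph{associated} if any two bounded, coordinatewise nondecreasing functions of finitely many of them have nonnegative covariance.

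\begin{theorem}\label{th:association}
The random variables $Z_{s,t}(F)$, with $s<t$ and $0\le F\in C_c(\R^4)$, are associated.
\end{theorem}

The strategy is taken from Mueller and Pu \cite{MP25}, who treat the one-dimensional heat equation with a H\"older coefficient. There too the solution is not known to be a differentiable function of the noise. They prove associativity for approximating equations, pass it to the weak limit, and then use it in place of Malliavin calculus to turn two-point estimates into ergodicity and a central limit theorem. Theorem \ref{th:association} is obtained in the same way. Its proof is short, and the statement may be known to experts. We use it twice: to deduce independence from vanishing covariances, and to compare the covariance of a part of the flow with that of the whole.

We borrow three other ideas. The path measure in Section \ref{sec:ass} is the continuum polymer of Clark and Mian \cite{CM24}, of which we construct the version we need. The description of second moments by a subordinator goes back to \cite{CSZ19}. Deleting the randomness near a boundary and showing that nothing is lost is the scheme of \cite{SS11,EF16}.

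Section \ref{sec:ass} contains the proof of Theorem \ref{th:association}. The local $\sigma$-fields are introduced in Section \ref{sec:local}, and Theorems \ref{th:noise} and \ref{th:spectral} are proved in Section \ref{sec:spectral}.

As for notation, $\|\cdot\|_k$ is the norm of $L^k(\P)$ and $\rho(x)=\e^{-|x|}$. Juxtaposition of kernels, as in $p_aZ_{s,t}p_b$, means composition. For random measures $N,N'$ we write $\Cov(N,N')$ for the measure $\E[N\otimes N']-\E N\otimes\E N'$. The positive constants $c,C$ may depend on $\theta$, on the time horizon and on the test functions, and their values vary.

\section{Associativity}\label{sec:ass}

We first state the known facts that we use. By \cite{Tsa24}, $Z^\eps$ converges to $Z$ in finite-dimensional distributions for the vague topology, and $Z$ has the following moments; see also \cite{GQT21,CSZ23}. Its mean is $\E Z_{s,s+t}(\d x,\d y)=p_t(y-x)\,\d x\,\d y$. Its second moment $\E[Z_{s,s+t}\otimes Z_{s,s+t}]$ has density $Q_t=H_t+K_t$, where $H_t=p_t\otimes p_t$ and
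\begin{align}\label{eq:K}
K_t(x,x';y,y')&=4\pi\iint_{0<a<b<t}\d a\,\d b\iint\d z\,\d z'\;p_a(z-x)p_a(z-x')\\
&\qquad\times j(b-a)\,p_{(b-a)/2}(z'-z)\,p_{t-b}(y-z')p_{t-b}(y'-z').\nonumber
\end{align}
Here $j(t)=\int_0^\infty t^{u-1}\e^{\theta u}\,\d u/\Gamma(u)$, which is locally integrable on $[0,\infty)$. The kernels $Q_t$ form a strongly continuous semigroup on $L^2(\R^4)$. The fourth moment is likewise given by a strongly continuous semigroup on $L^2(\R^8)$. Hence, for $t\le T$,
\begin{align}\label{eq:fourth}
\|Z_{0,t}(f\otimes h)\|_4\le C\|f\|_{L^2}\|h\|_{L^2}.
\end{align}

The $\sigma$-fields of time intervals with disjoint interiors are independent. Moreover, if $J_1<\dots<J_m$ are closed subintervals of $[s,t]$, then
\begin{align}\label{eq:gap}
\E[Z_{s,t}\mid\F_{J_1}\vee\dots\vee\F_{J_m}]=p_{\ell_0}Z_{J_1}p_{\ell_1}Z_{J_2}\cdots Z_{J_m}p_{\ell_m},
\end{align}
where $\ell_0,\dots,\ell_m$ are the lengths of the complementary intervals. Indeed, both statements hold exactly for $Z^\eps$. When tested against a nonnegative function in $C_c(\R^4)$, the variables in \eqref{eq:gap} are nonnegative and have the same means as their limits. So they are uniformly integrable in $\eps$, and the identity passes to the limit.

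\begin{lemma}\label{lem:generate}
Let $s=t_0<\dots<t_m=t$ and $\mathcal G_\eta=\bigvee_{i=1}^m\F_{t_{i-1}+\eta,\,t_i-\eta}$. Then $\mathcal G_\eta\uparrow\F_{s,t}$ as $\eta\downarrow0$. In particular, $\F_{s,t}=\bigvee_i\F_{t_{i-1},t_i}$.
\end{lemma}
\begin{proof}
Let $[a,b]\subset[s,t]$. Condition $Z_{a,b}(\varphi\otimes\psi)$ on the $\sigma$-fields of the intervals $[t_{i-1}+\eta,t_i-\eta]\cap[a,b]$. By \eqref{eq:gap}, the result has second moment $\langle\varphi^{\otimes2},HQH\cdots QH\psi^{\otimes2}\rangle$, where the time parameters of the factors $H$ tend to $0$ with $\eta$. By strong continuity this tends to $\langle\varphi^{\otimes2},Q_{b-a}\psi^{\otimes2}\rangle$. So the conditional expectations converge to $Z_{a,b}(\varphi\otimes\psi)$ in $L^2$.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $\varphi,\psi\in C_c(\R^2)$. Uniformly in $t\le T$, $\eta\le1$ and $x\in\R^2$, we have $\|Z_{0,t}(\rho\otimes1)\|_3\le C$ and
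\begin{align*}
\|Z_{0,t}(\varphi\otimes p_\eta(\cdot-x))\|_3\le C\eta^{-1}\rho(x),\qquad\|Z_{0,t}(p_\eta(\cdot-x)\otimes\psi)\|_3\le C\eta^{-1}.
\end{align*}
\end{lemma}
\begin{proof}
Let $\square_i=i+[0,1)^2$ for $i\in\Z^2$. The variable $Z_{0,t}(\square_i\times\square_k)$ has mean at most $C\e^{-c|i-k|^2}$, and it is bounded in $L^4$ by \eqref{eq:fourth}. By H\"older's inequality its $L^3$ norm is at most $C\e^{-c|i-k|^2}$. Bound each test function by its supremum on each square, and sum.
\end{proof}

Let $W_{s,t}$ be Wiener measure on $C([s,t],\R^2)$ with Lebesgue initial distribution.

\begin{proof}[Proof of Theorem \ref{th:association}]
By the Feynman--Kac formula,
\begin{align*}
Z^\eps_{s,t}(F)=\int F(\gamma_s,\gamma_t)\exp\Big(\xi(k_\gamma)-\tfrac12\|k_\gamma\|_{L^2}^2\Big)W_{s,t}(\d\gamma),
\end{align*}
where $k_\gamma(r,y)=\sqrt{\beta_\eps}\,\one_{[s,t]}(r)\eps^{-2}\chi((\gamma_r-y)/\eps)\ge0$. Condition on the values of $\xi$ on the dyadic cubes of side $2^{-m}$ in $[-m,m]^3$. This replaces $k_\gamma$ by its projection onto step functions, which is still nonnegative. For $F\ge0$, the conditional expectations are therefore nondecreasing functions of finitely many independent variables, and so they are associated \cite[Theorem 2.1 and (P$_4$)]{EPW67}. Associativity is preserved by convergence in law \cite[(P$_5$)]{EPW67}. Let $m\to\infty$ and then $\eps\to0$.
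\end{proof}

Let $\mathcal I$ be the closure in probability of the polynomials with nonnegative coefficients in the variables of Theorem \ref{th:association}. This class is closed under sums, products and limits in probability, and it is associated by (P$_4$) and (P$_5$) of \cite{EPW67}. For $X_i,X_k'\in\mathcal I\cap L^2$ and Lipschitz functions $f,g$ we thus have
\begin{align}\label{eq:Newman}
|\Cov(f(X_1,\dots,X_m),g(X_1',\dots,X_m'))|\le\sum_{i,k}\Lip_i(f)\Lip_k(g)\Cov(X_i,X_k'),
\end{align}
where $\Lip_i$ is the Lipschitz constant in the $i$th variable; see \cite{New80,BuS98}.

Next we extend associativity to functionals of whole paths.

\begin{proposition}\label{prop:polymer}
For $s<t$ there is a positive linear map $M_{s,t}:L^1(W_{s,t})\to L^1(\F_{s,t})$, defined in a translation covariant way, with the following properties.
\begin{enumerate}
\item $\E M_{s,t}(F)=W_{s,t}(F)$, and $M_{s,t}(F)=Z_{s,t}(F)$ if $F$ depends only on $(\gamma_s,\gamma_t)$.
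\item $M_{s,t}(F)\in\mathcal I$ if $F\ge0$.
\item If $[a,b]\subset[s,t]$, then $\E[M_{s,t}(F)\mid\F_{a,b}]=M_{a,b}(\bar F)$, where $\bar F$ is the $W_{s,t}$-conditional expectation of $F$ given $\gamma|_{[a,b]}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F$ be a bounded Borel function of $(\gamma_{t_0},\dots,\gamma_{t_m})$, where $s=t_0<\dots<t_m=t$, that vanishes unless $(\gamma_s,\gamma_t)$ lies in a compact set. For small $\eta>0$ put
\begin{align}\label{eq:Meta}
M^\eta(F)=\int F(x_0,\dots,x_m)\prod_{i=1}^m\big(p_\eta Z_{t_{i-1}+\eta,\,t_i-\eta}\,p_\eta\big)(x_{i-1},x_i)\,\d x_0\cdots\d x_m.
\end{align}
By \eqref{eq:gap} and independence, $M^\eta(F)$ is a $\mathcal G_\eta$-martingale as $\eta\downarrow0$, with mean $W_{s,t}(F)$. It is dominated by $\E[Z_{s,t}(\varphi\otimes\psi)\mid\mathcal G_\eta]$ for suitable $\varphi,\psi\in C_c(\R^2)$. Hence it converges in $L^2$ to a limit $M_{s,t}(F)$.

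Suppose we add times on which $F$ does not depend, and let $\mathcal G'_\eta\subset\mathcal G_\eta$ be the new $\sigma$-fields. By \eqref{eq:gap}, the new version of \eqref{eq:Meta} equals $\E[M^\eta(F)\mid\mathcal G'_\eta]=\E[M_{s,t}(F)\mid\mathcal G'_\eta]$. By Lemma \ref{lem:generate} it has the same limit. So $M_{s,t}$ is well defined, positive and linear on these cylinder functions. Since $\|M_{s,t}(F)\|_1\le W_{s,t}(|F|)$, it extends to $L^1(W_{s,t})$.

By density it suffices to check (1)--(3) for continuous cylinder functions with compact support. Part (1) follows from \eqref{eq:gap} and Lemma \ref{lem:generate}. For (2), each kernel in \eqref{eq:Meta} belongs to $\mathcal I$ at each point and is continuous in $L^1$, so we may approximate the integral by Riemann sums. For (3), include $a$ and $b$ among the $t_i$. Conditioning \eqref{eq:Meta} on $\F_{a,b}$ then replaces the factors outside $[a,b]$ by heat kernels.
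\end{proof}

\section{Local $\sigma$-fields and independence}\label{sec:local}

For a path $\gamma\in C([s,t],\R^2)$, write $\gamma\subset D$ if its graph $\{(r,\gamma_r):s\le r\le t\}$ lies in $D$. For open $D\subset\R^3$ define
\begin{align*}
\F(D)=\sigma\big(M_{s,t}(F\one_{\{\gamma\subset D\}}):\ s<t,\ F\in L^1(W_{s,t})\big).
\end{align*}
This is increasing in $D$. Theorem \ref{th:noise}(1) follows from Proposition \ref{prop:polymer} and Lemma \ref{lem:generate}. Graphs are compact, so
\begin{align}\label{eq:up}
\F(D_m)\uparrow\F(D)\quad\text{whenever }D_m\uparrow D.
\end{align}

\begin{proof}[Proof of Theorem \ref{th:noise}(2)]
A graph is connected, so it lies in $D\cup D'$ only if it lies in $D$ or in $D'$. This gives $\F(D\cup D')=\F(D)\vee\F(D')$.

We turn to independence. The $\sigma$-field $\F(D)$ is generated by the variables $M_{s,t}(F)$ with $0\le F\le\one_{\{\gamma\subset A\}}$ and $A\subset D$ compact. These belong to $\mathcal I\cap L^2$. Let $M_{s',t'}(F')$ be such a variable for a compact set $A'\subset D'$. By \eqref{eq:Newman}, it is enough to prove that $\Cov(M_{s,t}(F),M_{s',t'}(F'))=0$.

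This is clear if the time intervals have disjoint interiors. Otherwise, by Lemma \ref{lem:generate}, the two variables are conditionally independent given the $\sigma$-field of $[s,t]\cap[s',t']$. By Proposition \ref{prop:polymer}(3) we may therefore assume that $[s,t]=[s',t']$. We write $M=M_{s,t}$.

Let $\tau=(t-s)/n$, $t_k=s+k\tau$ and $F_n=\prod_{k=0}^n\one_A(t_k,\gamma_{t_k})$. Define $F_n'$ from $A'$ in the same way. Since $M(F_n-F)$ and $M(F_n'-F')$ belong to $\mathcal I$, associativity gives
\begin{align*}
0\le\Cov(M(F),M(F'))\le\Cov(M(F_n),M(F_n'))=\lim_{\eta\to0}\Cov(M^\eta(F_n),M^\eta(F_n')).
\end{align*}
Let $w_k$ denote multiplication by $\one_A(t_k,x)\one_{A'}(t_k,x')$. By \eqref{eq:Meta},
\begin{align*}
\E[M^\eta(F_n)M^\eta(F_n')]=\big\langle1,\,w_0(H_\eta Q_{\tau-2\eta}H_\eta)w_1\cdots(H_\eta Q_{\tau-2\eta}H_\eta)w_n1\big\rangle.
\end{align*}
Write $Q=H+K$ and expand. The term without $K$ is the product of the means. We group the other terms according to their last factor $K$. Suppose that it lies between $w_k$ and $w_{k+1}$.

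Everything to the right of this factor is at most $1$. Since $H\le Q$, the part to the left of $w_k$ has total mass at most $\|Z_{s,t_k}(\varphi\otimes1)\|_2^2\le C$ for a fixed $\varphi\in C_c(\R^2)$, by Lemma \ref{lem:moment}. The factor $w_k$ forces $|x-x'|\ge d:=\dist(A,A')>0$. Finally, by \eqref{eq:K},
\begin{align*}
(H_\eta K_{\tau-2\eta}1)(x,x')\le C\int_0^\tau p_{2a}(x-x')\,\d a.
\end{align*}
Summing over $k$, we find that the covariance is at most $C\sup_{a\le\tau}a^{-1}\e^{-d^2/(4a)}$. This tends to $0$ as $n\to\infty$.
\end{proof}

\section{The spectral formula}\label{sec:spectral}

In this section we prove Theorem \ref{th:spectral} and complete the proof of Theorem \ref{th:noise}. By translation invariance we take $X=Z_{0,T}(\varphi\otimes\psi)$. For large $n$ let
\begin{align*}
\tau=T/n,\qquad\eta=\tau^2,\qquad\delta=\tau^{1/3},\qquad I_k=[(k-1)\tau+\eta,\,k\tau-\eta],\quad1\le k\le n.
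\end{align*}
We call the slabs $I_k\times\R^2$ \emph{steps}, and the remaining parts of $[0,T]\times\R^2$ \emph{gaps}. Let $r_k$ be the left endpoint of $I_k$. The symbols $H,K,Q$ without a time index refer to time $\tau-2\eta$. For two-particle kernels $P_1,\dots,P_n$ put
\begin{align*}
[P_k]=\big\langle\varphi^{\otimes2},\,H_\eta P_1H_{2\eta}P_2\cdots H_{2\eta}P_nH_\eta\,\psi^{\otimes2}\big\rangle.
\end{align*}

We begin by expressing such products through $\mu$. The L\'evy measure of $L$ is
\begin{align}\label{eq:Pi}
\Pi(\d t\,\d z)=t^{-1}\e^{-t}p_{t/2}(z)\,\d t\,\d z=4\pi\e^{-t}p_t(z)^2\,\d t\,\d z,
\end{align}
and
\begin{align}\label{eq:potential}
\int_0^\infty\e^{\theta u}\,\P\{L_u\in\d t\,\d z\}\,\d u=\e^{-t}j(t)p_{t/2}(z)\,\d t\,\d z.
\end{align}
Comparing \eqref{eq:mu} with \eqref{eq:K}, we see that $\mu$ has total mass $\E X^2$.

For a Borel set $U\subset\R^3$, let $K_k^U$ be the kernel \eqref{eq:K} at time $\tau-2\eta$, with the integral restricted to $(r_k+a,z)\in U$. Let $\mathcal E_n(U)$ be the event that $R$ lies in the union of the steps and that, in each step which $R$ meets, its earliest point belongs to $U$. The empty set belongs to $\mathcal E_n(U)$.

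\begin{lemma}\label{lem:renewal}
We have $[H+K_k^U]=\mu(\mathcal E_n(U))$. Moreover, $\mu\{R\text{ meets a gap}\}\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Expand the product. The term with no factor $K$ is $(\E X)^2=\mu\{\emptyset\}$. Consider the term with factors $K$ in the steps $k_1<\dots<k_m$. By the semigroup property of $p$, it is the integral of
\begin{align*}
4\pi(p_{a_1}\varphi)(z_1)^2&\prod_{i=1}^mj(b_i-a_i)p_{(b_i-a_i)/2}(z_i'-z_i)\\
&\times\prod_{i=1}^{m-1}4\pi p_{a_{i+1}-b_i}(z_{i+1}-z_i')^2\times(p_{T-b_m}\psi)(z_m')^2
\end{align*}
over $a_i<b_i$ in $I_{k_i}$ and $z_i,z_i'\in\R^2$, subject to $(a_i,z_i)\in U$.

Now consider the part of $\mathcal E_n(U)$ on which $R$ meets exactly these steps. There the L\'evy process in \eqref{eq:mu} passes from each of the steps to the next by a single jump. Apply the compensation formula at these $m-1$ jumps. This splits the path into $m$ independent pieces of durations $u_1,\dots,u_m$, with $u=u_1+\dots+u_m$, joined by jumps of intensity $\Pi$. Since $S$ increases, a piece stays in its step if and only if its endpoints $(a_i,z_i)$ and $(b_i,z_i')$ are in that step. Integrate out each $u_i$ by \eqref{eq:potential}, and use \eqref{eq:Pi} for the jumps. The exponential factors cancel against $\e^{S_u}$, and we obtain the same integral.

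For the second claim, let $\Lambda_n$ be the closure of the union of the gaps. For every ball $O$ we have $|\Lambda_n^\eta\cap O|\le Cn\eta=o(1/\log(1/\eta))$. The nonempty part of $\mu$ is the image, under $(w,u,\omega)\mapsto w+R_u(\omega)$, of a finite measure that is absolutely continuous with respect to $\d w\,\d u\,\d\P$. The claim now follows from Lemma \ref{lem:cover}.
\end{proof}

Fix an open set $D$. We build an approximation of $X$ that uses only the randomness in $D$. Write $Z_k=Z_{I_k}$. The map $F\mapsto M_{I_k}(F\one_{\{\gamma\subset D\}})$, for $F\in C_c(\R^4)$ evaluated at the endpoints of $\gamma$, is positive, linear and dominated by $Z_k$. It is therefore given by a random measure $Z_k^\ins\le Z_k$. Let
\begin{align*}
Z_k^\out=Z_k-Z_k^\ins,\qquad\widetilde Z_k=Z_k^\ins+\E Z_k^\out,
\end{align*}
and
\begin{align*}
X_n^D=\big\langle\varphi,\,p_\eta\widetilde Z_1p_{2\eta}\widetilde Z_2\cdots p_{2\eta}\widetilde Z_np_\eta\psi\big\rangle.
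\end{align*}
In words, a path that is not contained in $D$ during a step feels no disorder in that step. The variable $X_n^D$ is $\F(D)$-measurable.

\begin{proposition}\label{prop:main}
Let $c_n(D)=\E[XX_n^D]$. Then $\E[(X_n^D)^2]\le c_n(D)$, and
\begin{align}\label{eq:cn}
\mu\{R\subset D\}\le\liminf_{n\to\infty}c_n(D)\le\limsup_{n\to\infty}c_n(D)\le\mu\{R\subset\overline D\}.
\end{align}
\end{proposition}
\begin{proof}
Put $G_k=\Cov(Z_k,Z_k^\ins)$. By \eqref{eq:gap} and the independence of the steps,
\begin{align*}
c_n(D)=[H+G_k],\qquad\E[(X_n^D)^2]=[H+\Cov(Z_k^\ins,Z_k^\ins)].
\end{align*}
By Proposition \ref{prop:polymer}(2), the masses that $Z_k^\ins$ and $Z_k^\out$ give to bounded Borel sets belong to $\mathcal I$. So all the covariance measures between $Z_k^\ins$ and $Z_k^\out$ are nonnegative on product sets, and hence nonnegative. Therefore
\begin{align}\label{eq:order}
0\le\Cov(Z_k^\ins,Z_k^\ins)\le G_k\le K.
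\end{align}
This proves the first claim.

To prove \eqref{eq:cn}, we compare $G_k$ with $K_k^U$ and $K_k^V$, where
\begin{align*}
U=\{w:\dist(w,D^c)>3\delta\},\qquad V=\{w:\dist(w,D)\le3\delta\}.
\end{align*}
As in \eqref{eq:K}, $x'$ denotes the starting point of the second particle. Call $x'$ \emph{deep} if $\dist((r_k,x'),D^c)>\delta$. Let $e_k$ be the restriction of $\E[Z_k\otimes Z_k^\out]$ to deep $x'$. Let $e_k'$ be the part of the integral \eqref{eq:K} on which $|z-x'|>\delta$. We claim that
\begin{align}\label{eq:sandwich}
K_k^U\le G_k+e_k+e_k',\qquad G_k\le K_k^V+e_k'.
\end{align}
For deep $x'$ we have $K_k^U-G_k\le K-G_k=\Cov(Z_k,Z_k^\out)\le e_k$. If $x'$ is not deep, then $(r_k+a,z)\in U$ forces $|z-x'|>\delta$, because $a\le\tau\le\delta$. In that case $K_k^U\le e_k'$. This proves the first inequality. For the second, $G_k$ is at most $K$ and is carried by $\{(r_k,x')\in D\}$. On this set, $(r_k+a,z)\notin V$ forces $|z-x'|>\delta$.

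Next we show that the errors are small:
\begin{align}\label{eq:error}
\int\rho(x)\rho(x')\,\d(e_k+e_k')\le C\exp(-c\tau^{-1/3}).
\end{align}
For $e_k'$, bound $\rho(x)$ by $1$ and integrate \eqref{eq:K} in $y,y',z',x$. What remains is at most $C\sup_{a\le\tau}\P\{|B(a)|>\delta\}$, and $\delta^2/\tau=\tau^{-1/3}$. For $e_k$, the integral equals $\E[NN']$, where $N=Z_k(\rho\otimes1)$ and $N'=Z_k^\out(\rho\one_{\rm deep}\otimes1)\le N$. A path started at a deep point must move by at least $\delta/2$ to leave $D$ during the step. Hence $\E N'\le C\e^{-c\delta^2/\tau}$ by Proposition \ref{prop:polymer}(1). Since $\E[NN']\le(\E N^3)^{1/2}(\E N')^{1/2}$, Lemma \ref{lem:moment} gives \eqref{eq:error}.

Now suppose that $0\le P_k,P_k'\le Q$ and $P_k\le P_k'+e_k+e_k'$. Replace $P_k$ by $\min(P_k,P_k')$ one index at a time, and bound all the other factors by $Q$. By the semigroup property,
\begin{align*}
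[P_k]-[P_k']\le\sum_{k=1}^n\big\langle\varphi^{\otimes2},\,Q_{(k-1)\tau}H_\eta\,(e_k+e_k')\,H_\eta Q_{T-k\tau}\,\psi^{\otimes2}\big\rangle.
\end{align*}
The weight to the left of $e_k+e_k'$ is
\begin{align*}
\E\big[Z_{0,(k-1)\tau}(\varphi\otimes p_\eta(\cdot-x))\,Z_{0,(k-1)\tau}(\varphi\otimes p_\eta(\cdot-x'))\big]\le C\eta^{-2}\rho(x)\rho(x'),
\end{align*}
by Lemma \ref{lem:moment} and the Cauchy--Schwarz inequality. In the same way, the weight to the right is at most $C\eta^{-2}$. So the sum is at most $Cn\eta^{-4}\exp(-c\tau^{-1/3})=o(1)$. Applying this to \eqref{eq:sandwich} and using Lemma \ref{lem:renewal}, we obtain
\begin{align*}
\mu(\mathcal E_n(U))-o(1)\le c_n(D)\le\mu(\mathcal E_n(V))+o(1).
\end{align*}

If $R\subset D$, then $R\subset U$ for large $n$, because $R$ is compact. Since $\mu\{R\text{ meets a gap}\}\to0$, the lower bound in \eqref{eq:cn} follows.

For the upper bound, note that $\mu$-almost every $R$ lies on the graph of a continuous function of time. So the diameters of its intersections with the steps tend to $0$ uniformly. If $R\not\subset\overline D$, then $R\notin\mathcal E_n(V)$ for all large $n$. Dominated convergence finishes the proof.
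\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spectral}]
(1) Since $X_n^D$ is $\F(D)$-measurable, Proposition \ref{prop:main} gives
\begin{align*}
\|\E[X\mid\F(D)]\|_2^2\ge2\E[XX_n^D]-\E[(X_n^D)^2]\ge c_n(D).
\end{align*}
By \eqref{eq:cn}, the left side of \eqref{eq:spectral} is at least the right side.

For the reverse inequality, assume first that $D$ is a finite union of boxes, and let $D'=\R^3\setminus\overline D$. The set $\partial D$ satisfies \eqref{eq:thin}, so it is polar by Lemma \ref{lem:cover}. Hence $\mu\{R\subset D\cup D'\}=\E X^2$, and Proposition \ref{prop:main} yields
\begin{align*}
\|X-X_n^{D\cup D'}\|_2^2\le\E X^2-c_n(D\cup D')\to0.
\end{align*}
The kernel $\widetilde Z_k$ for $D\cup D'$ is the kernel $\widetilde Z_k$ for $D$ plus the centered version of $Z_k^\ins$ for $D'$. These centered terms are independent of one another. By Theorem \ref{th:noise}(2), they are jointly independent of $\F(D)$. By multilinearity,
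\begin{align*}
\E[X_n^{D\cup D'}\mid\F(D)]=X_n^D.
\end{align*}
Thus $X_n^D\to\E[X\mid\F(D)]$ in $L^2$, and
\begin{align*}
\|\E[X\mid\F(D)]\|_2^2=\lim_{n\to\infty}c_n(D)\le\mu\{R\subset\overline D\}=\mu\{R\subset D\}.
\end{align*}
A general open set is an increasing union of finite unions of boxes. Both sides of \eqref{eq:spectral} are continuous along such a union, by \eqref{eq:up} and the compactness of $R$.

(2) The variables $X$ generate $\F$. So by (1), $\F(\R^3\setminus\Lambda)=\F$ if and only if $\mu\{R\cap\Lambda\ne\emptyset\}=0$ for all $s,t,\varphi,\psi$. When $\varphi$ and $\psi$ are nonzero, the weight in \eqref{eq:mu} is strictly positive on $\{s<a,\ a+S_u<t\}$. Hence this condition says exactly that $\Lambda$ is polar.

Let $\Lambda$ be polar, and let $D,D'$ be as in the proof of (1). Then $\Lambda\cup\partial D$ is polar, so $\F(D\setminus\Lambda)\vee\F(D')=\F$. Since $\F(D')$ is independent of $\F(D)\supset\F(D\setminus\Lambda)$, every $N\in L^2(\F(D))$ satisfies
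\begin{align*}
N=\E[N\mid\F(D\setminus\Lambda)\vee\F(D')]=\E[N\mid\F(D\setminus\Lambda)].
\end{align*}
So $\F(D\setminus\Lambda)=\F(D)$. This extends to every open $D$ by \eqref{eq:up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:noise}]
Parts (1) and (2) were proved in Section \ref{sec:local}. Part (3) follows from Lemma \ref{lem:cover} and Theorem \ref{th:spectral}(2). Taking $\Lambda$ to be a plane, we see that the $\sigma$-fields $\F(D)$ form a noise over $\R^3$. It is nontrivial because $K_t\ne0$.

If $X\in L^2$ satisfies \eqref{eq:linear} for all cuts, then it does so for the cuts of $(s,t)\times\R^2$ at a fixed time. By (1), $X$ then satisfies \eqref{eq:linear} for the noise $\{\F_{s,t}\}$ over $\R$. That noise is black \cite{GT25}, so $X=0$.
\end{proof}

\section{Discussion on rough boundaries}\label{sec:rough}

White noise factorizes along every closed set of measure zero. The stochastic heat flow does not, and the logarithm in \eqref{eq:thin} marks the threshold.

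\begin{proposition}
For every $\alpha\in(0,1)$ there is a closed set $\Lambda\subset\R^3$ such that $\F(\R^3\setminus\Lambda)\ne\F$, although $|\Lambda^\delta\cap O|\le C_O(\log(1/\delta))^{-\alpha}$ for every ball $O$ and all $\delta<1/2$.
\end{proposition}
\begin{proof}
Let $\mathcal C=\bigcap_k\mathcal C_k\subset[0,1]$ be the symmetric Cantor set whose $k$th stage $\mathcal C_k$ consists of $2^k$ intervals of length $2^{-k}(k+1)^{-\alpha}$. Then $\Lambda=\mathcal C\times\R^2$ satisfies the volume bound. By Theorem \ref{th:spectral}, it suffices to show that $\Lambda$ is not polar.

Let $f_k=\one_{\mathcal C_k}/|\mathcal C_k|$. By construction, the integral of $f_k$ over an interval of length $r\le1$ is at most $Cr\log^\alpha(\e/r)$, uniformly in $k$. Let $a$ be uniform on $[-1,1]$ and independent of $S$, and put $N_k=\int_0^1f_k(a+S_u)\,\d u$. For $u\le1$, the density of $a+S_u$ is at most $\frac12$, and on $[0,1]$ it is at least $\frac12\P\{S_1\le1\}$. In particular, $\E N_k\ge c$.

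For $r\le1$ we have
\begin{align*}
\int_0^1\frac{r^{u-1}\e^{-r}}{\Gamma(u)}\,\d u\le2\int_0^1ur^{u-1}\,\d u\le\frac{C}{r\log^2(\e/r)}.
\end{align*}
The Markov property and a dyadic decomposition in $r$ now give
\begin{align*}
\E N_k^2\le C\int\d b\,f_k(b)\int_0^1\frac{f_k(b+r)}{r\log^2(\e/r)}\,\d r\le C\sum_{m\ge1}m^{\alpha-2}<\infty.
\end{align*}
Hence $\P\{N_k>0\}\ge c$ for all $k$. The closed range of $a+S$ over $[0,1]$ therefore meets each $\mathcal C_k$ with probability at least $c$. By compactness, it meets $\mathcal C$ with probability at least $c$.
\end{proof}

\appendix
\section{}

The following covering estimate shows that the range of $L$ is too small to meet thin sets.

\begin{lemma}\label{lem:cover}
Let $\Lambda\subset\R^3$ be closed, let $O$ be a ball, and let $u,r>0$ and $\delta\in(0,\frac12)$. Then
\begin{align*}
\int_O\P\Big\{(w+R_u)\cap\Lambda\ne\emptyset,\ \sup_{v\le u}|L_v|\le r\Big\}\,\d w\le C(1+u)\log(1/\delta)\,|\Lambda^\delta\cap O^r|.
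\end{align*}
In particular, \eqref{eq:thin} implies that $\Lambda$ is polar.
\end{lemma}
\begin{proof}
By \eqref{eq:Pi},
\begin{align}\label{eq:jumps}
\int\min(1,|w|/\delta)\,\Pi(\d w)\le\int_0^\infty\frac{\e^{-t}}{t}\min\Big(1,\frac{t+\sqrt t}{\delta}\Big)\d t\le C\log(1/\delta).
\end{align}
So $L$ has finite variation. It has no drift, and hence it is the sum of its jumps.

Set $v_0=0$, and let $v_{i+1}$ be the first time after $v_i$ at which $L$ is at distance at least $\delta$ from $L_{v_i}$. On each interval $(v_i,v_{i+1}]$, the sum of $\min(1,|\Delta L_v|/\delta)$ over the jumps is at least $1$. By \eqref{eq:jumps}, the number $N$ of indices $i$ with $v_i\le u$ satisfies $\E N\le1+Cu\log(1/\delta)$.

The closed $\delta$-balls around these $N$ points $L_{v_i}$ cover $R_u$. Suppose that $\sup_{v\le u}|L_v|\le r$, that $w\in O$, and that $w+R_u$ meets $\Lambda$. Then $w+L_{v_i}\in\Lambda^\delta\cap O^r$ for one of these points. The set of such $w$ has measure at most $N|\Lambda^\delta\cap O^r|$, and taking expectations proves the inequality. For the last claim, let $\delta\to0$ along a sequence given by \eqref{eq:thin} for the ball $O^r$, and then let $r\to\infty$.
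\end{proof}

\begin{thebibliography}{99}

\bibitem{BuS98}
Bulinski, A. V. and Shabanovich, E. (1998). Asymptotic behavior of some functionals of positively and negatively dependent random fields. {\it Fundam. Prikl. Mat.} {\bf 4} 479--492.

\bibitem{CSZ19}
Caravenna, F., Sun, R. and Zygouras, N. (2019). The Dickman subordinator, renewal theorems, and disordered systems. {\it Electron. J. Probab.} {\bf 24} Paper No. 101.

\bibitem{CSZ23}
Caravenna, F., Sun, R. and Zygouras, N. (2023). The critical 2d stochastic heat flow. {\it Invent. Math.} {\bf 233} 325--460.

\bibitem{CM24}
Clark, J. and Mian, B. (2024). Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510.

\bibitem{EF16}
Ellis, T. and Feldheim, O. N. (2016). The Brownian web is a two-dimensional black noise. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 52} 162--172.

\bibitem{EPW67}
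Esary, J. D., Proschan, F. and Walkup, D. W. (1967). Association of random variables, with applications. {\it Ann. Math. Statist.} {\bf 38} 1466--1474.

\bibitem{GGH26}
Ganguly, S., Ginsburg, V. and Himwich, Z. (2026). Temperature chaos in directed polymers. arXiv:2607.18194.

\bibitem{GQT21}
Gu, Y., Quastel, J. and Tsai, L.-C. (2021). Moments of the 2D SHE at criticality. {\it Probab. Math. Phys.} {\bf 2} 179--219.

\bibitem{GT25}
Gu, Y. and Tsai, L.-C. (2025). Stochastic heat flow is a black noise. arXiv:2506.16484.

\bibitem{HP24}
Himwich, Z. and Parekh, S. (2024). The directed landscape is a black noise. arXiv:2404.16801.

\bibitem{MP25}
Mueller, C. and Pu, F. (2025). Spatial fluctuation for stochastic heat equation with H\"older coefficients. arXiv preprint.

\bibitem{New80}
Newman, C. M. (1980). Normal fluctuations and the FKG inequalities. {\it Comm. Math. Phys.} {\bf 74} 119--128.

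\bibitem{SS11}
Schramm, O. and Smirnov, S. (2011). On the scaling limits of planar percolation. With an appendix by C. Garban. {\it Ann. Probab.} {\bf 39} 1768--1814.

\bibitem{Tsa24}
Tsai, L.-C. (2024). Stochastic heat flow by moments. arXiv:2410.14657.

\bibitem{Tsi04}
Tsirelson, B. (2004). Nonclassical stochastic flows and continuous products. {\it Probab. Surv.} {\bf 1} 173--298.

\bibitem{TV98}
Tsirelson, B. and Vershik, A. (1998). Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations. {\it Rev. Math. Phys.} {\bf 10} 81--145.

\end{thebibliography}
\end{document}
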